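\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
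\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\begin{abstract}
Buckmaster, De Lellis and Sz\'ekelyhidi constructed periodic solutions of the 3D
incompressible Euler equations with prescribed kinetic energy in the class
$C^{1/5-\varepsilon}$. The exponent has since been raised to $1/3-\varepsilon$, as
Onsager conjectured. The most regular non-conservative solutions known so far, due to
Isett, miss the critical modulus of continuity $d^{1/3}$ by a factor
$\exp(B\sqrt{\log d^{-1}\log\log d^{-1}})$. The obstruction to doing better is the
large factor which is lost at every step of a convex integration scheme.

We give a scheme, based on nested shear flows, in which the accumulating factor tends
to one. As a result, every positive Lipschitz function is the kinetic energy of a
periodic Euler flow with space-time modulus of continuity
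$d^{1/3}(\log d^{-1})^{\Gamma}$, where $\Gamma$ is an absolute constant.
\end{abstract}

\title[Dissipative Euler flows near the Onsager threshold]
{Nested shears and dissipative Euler flows within a logarithmic factor of the Onsager threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\T=\R/\Z$. The purpose of this paper is to prove the following statement.

\begin{theorem}\label{t:main}
There is an absolute constant $\Gamma$ with the following property. For every
Lipschitz function $e:[0,1]\to(0,\infty)$ there is a continuous distributional
solution $(v,p)$ on $\T^3\times[0,1]$ of the Euler equations
\begin{equation}\label{e:Euler}
\partial_t v+\div(v\otimes v)+\nabla p=0,\qquad \div v=0,
\end{equation}
such that
\begin{equation}\label{e:energy}
\int_{\T^3}|v|^2(x,t)\,dx=e(t)\qquad\text{for all }t\in[0,1]
\end{equation}
and, for some constant $C_e$ and all $z,z'\in\T^3\times[0,1]$ with $0<|z-z'|\le\frac12$,
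\begin{equation}\label{e:modulus}
|v(z)-v(z')|\le C_e\,|z-z'|^{1/3}\Bigl(\log\frac1{|z-z'|}\Bigr)^{\Gamma}.
\end{equation}
Moreover $p\in C^{2/3-\varepsilon}(\T^3\times[0,1])$ for every small $\varepsilon>0$.
\end{theorem}

Onsager \cite{Onsager} singled out $1/3$ as the H\"older exponent which separates
conservation of energy from anomalous dissipation. Conservation above $1/3$ was proved
by Constantin, E and Titi \cite{CET}, after work of Eyink \cite{Eyink}. By the
refinement in \cite{CCFS}, energy is conserved as soon as the modulus of continuity is
$o(d^{1/3})$. In particular Theorem \ref{t:main} is false for every $\Gamma<0$, so that
\eqref{e:modulus} is optimal up to the power of the logarithm.

The first continuous and H\"older continuous solutions with prescribed energy are due
to De Lellis and Sz\'ekelyhidi \cite{DS1,DS2}. Isett \cite{Isett15} reached all
exponents below $1/5$, and Buckmaster, De Lellis and Sz\'ekelyhidi \cite{BDS} obtained
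\eqref{e:energy} in that range for smooth positive $e$. Using the Mikado flows of
\cite{DaS}, Isett \cite{Isett13} then reached all exponents below $1/3$. For each such
exponent the energy was prescribed by Buckmaster, De Lellis, Sz\'ekelyhidi and Vicol
\cite{BDSV}, and rough energy profiles were treated in \cite{DRT}. Other proofs of the
conjecture and stronger forms of it, again with a loss of a positive power, are in
\cite{NV,GR,GKN}.

The closest earlier result is \cite[Theorem 1]{IsettEnd}. It provides a nontrivial
solution, compactly supported in time, with spatial modulus of continuity
\begin{equation}\label{e:Isett}
d^{1/3}\exp\Bigl(B\sqrt{\log d^{-1}\,\log\log d^{-1}}\Bigr).
\end{equation}
To our knowledge this was the best regularity available for a solution which does not
conserve energy. Theorem \ref{t:main} replaces the exponential factor by a power of
$\log d^{-1}$, and also prescribes the energy. It does not settle the endpoint case
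$\Gamma=0$. We make no claim about compact support in time or the local energy
inequality, and we have not tried to make $\Gamma$ small.

\subsection{An Euler--Reynolds system with a stress of rank one}
Extend $e$ by constants to $\R$. We use the conventions
$(\div M)_i=\partial_jM_{ij}$ and $(Dv)_{ij}=\partial_jv_i$. At stage $q$ we shall have
a smooth solution on $\T^3\times\R$ of
\begin{equation}\label{e:ER}
\partial_tv_q+\div(v_q\otimes v_q+b_q\otimes b_q+E_q)+\nabla p_q=0,\qquad
\div v_q=0,\qquad \int v_q\,dx=0.
\end{equation}
The vector field $b_q$ is the amplitude of the next oscillation. The matrix $E_q$ is a
much smaller error and need not be symmetric.

The parameters depend on two large integers $c$ and $q_0$:
\begin{equation}\label{e:parameters}
\begin{gathered}
P_q=(q+q_0)^2,\qquad N_q=P_q^{\,c},\qquad K_q=N_q^{12},\qquad
\delta_{q+1}=N_q^{-6}\delta_q,\qquad \delta_1=P_0^{-11},\\
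S_q=\frac{K_q}{\delta_{q+1}},\qquad \lambda_q=\frac{S_q}{\delta_q^{1/2}},\qquad
\mu_q=\frac{\lambda_q}{N_q^{8}},\qquad \bar S_q=\frac{S_q}{N_q^{5}},\qquad
\rho_q=P_q^{11}\delta_{q+1}.
\end{gathered}
\end{equation}
The next oscillation will have amplitude about $\delta_q^{1/2}$, frequency about
$\lambda_q$ and gradient about $S_q$. Let $[F]_m$ be the supremum, over space and time,
of the norm of the $m$-th spatial differential of $F$. We measure smoothness by the
Gevrey norms
\[
\|F\|_\mu=\sup_{m\ge0}\frac{[F]_m}{\mu^m\,m!^2}.
\]

We now list the inductive hypotheses, omitting the index $q$. Set
\[
D_t=\partial_t+v\cdot\nabla,\qquad f=D_tb+b\cdot\nabla v .
\]
There are a smooth function $\varphi:\T^3\times\R\to[0,1]$, equal to $1$ on $\supp b$,
and a smooth real phase $\xi$ on $\Omega=\{\varphi>0\}$, such that
\begin{equation}\label{e:H_phase}
D_t\xi=0,\qquad b\cdot\nabla\xi=0,\qquad|\nabla\xi|\ge\tfrac12\qquad\text{on }\Omega .
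\end{equation}
The decisive hypothesis is the \emph{pointwise} bound
\begin{equation}\label{e:H_flux}
|b|\,|f|\le K .
\end{equation}
The other ones leave room to spare (norms involving $\xi$ are taken on $\Omega$):
\begin{gather}
|b||\nabla\xi|\le P^8\delta^{1/2},\quad \|b\|_\mu\le P^8\delta^{1/2},\quad
\|f\|_\mu\le P^8K\delta^{-1/2},\quad\|\nabla\xi\|_\mu\le P^8,\quad\|\varphi\|_\mu\le1,
\label{e:H_size}\\
\|Dv\|_\mu+\|D_t\varphi\|_\mu\le\bar S,\qquad\|D_tf\|_\mu\le\bar SK\delta^{-1/2},
\label{e:H_slow}\\
\|E\|_\mu\le\frac{\delta_{q+1}}N,\qquad
\Bigl|(1-\rho)e(t)-\int\bigl(|v|^2+|b|^2\bigr)\,dx\Bigr|\le\frac{\delta_{q+1}}N .
\label{e:H_error}
\end{gather}

\subsection{The new ingredients}
The number $K_q=\delta_{q+1}\delta_q^{1/2}\lambda_q$ has the dimensions of an energy
flux. In earlier schemes it is multiplied at each step by at least a large constant.
Balancing the number of steps against the gaps between consecutive frequencies then
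leads to a loss $\exp(C\sqrt{\log d^{-1}})$ at best. Isett pointed out in
\cite{IsettEnd} the interest of an iteration in which this constant tends to one. Here
the factor is $1+C/P_q$. Every other estimate may lose powers of $P_q$, because those
losses do not accumulate. Informally, the mechanism is the following.

\begin{itemize}
\item[(a)] The wave $b\,G'(\lambda\xi)$ is locally a shear flow with gradient
$G''\sigma\otimes n$, where $n=\nabla\xi/|\nabla\xi|$. It is sustained by a stress
$G\,(r\otimes n+n\otimes r)$, and $|\sigma||r|\le|b||f|$. We produce this stress with
a single wave, of amplitude $b_{q+1}\approx Gr/\beta+\beta n$, where $\beta$ is small.
Its wave vector is chosen orthogonal to $\sigma$. The shear does not deform such a wave
vector, so the wave can be kept for many turnover times, and switching it on and off
costs little. Hence $f_{q+1}\approx\beta G''\sigma$, and
$|b_{q+1}||f_{q+1}|\approx|GG''||\sigma||r|$.
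\item[(b)] We use a profile $G$ for which $G'^2$ has mean one and $\sup|GG''|$ is
almost one.
\item[(c)] The same profile has thin layers on which $G''=0$. The unwanted components
of $b_{q+1}\otimes b_{q+1}$ are large, but they are balanced by auxiliary waves placed
in these layers, where there is no shear to work against.
\item[(d)] The waves occupy disjoint moving cells, so the stress is correct only on
time average. The discrepancy must be corrected over times on which a shear flow can be
very unstable. We keep all errors in the form $F(x,t,\lambda\xi)$, with $F$ varying
slowly in $x$. On such functions the interaction with the shear is nilpotent to leading
order, and no exponential growth occurs.
\end{itemize}

Several tools are borrowed. Transported phases and bounds on material derivatives come
from \cite{Isett15,BDS}. Trading a stress for its time average by means of a corrector
is due to Cheskidov and Luo \cite{CL}. Giri and Radu \cite{GR} combined finitely many
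such corrections with disjointly supported shear waves, and our Section
\ref{s:reynolds} is a variant of their Newton iteration; see also \cite{Kallen}.
Cutoffs tilted in space-time were used to control the energy in \cite{BDSV}. Lemma
\ref{l:null} is akin to the integration by parts in \cite{CHI}. The behaviour of plane
waves in a shear which underlies (a) is classical \cite{EP,CC}. Cascades of
oscillations, each evolving in the strain of the earlier ones, also appear in the
blow-up constructions \cite{CMZ,OAI}.

\subsection{The iteration proposition and the proof of Theorem \ref{t:main}}

\begin{proposition}\label{p:iterate}
There is an absolute integer $c$ such that the following holds for $q_0$ large enough,
depending on $e$. If \eqref{e:ER} and \eqref{e:H_phase}--\eqref{e:H_error} can be
satisfied at stage $q$, then they can be satisfied at stage $q+1$, in such a way that
$w=v_{q+1}-v_q$ obeys
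\begin{equation}\label{e:increment}
[w]_0+\lambda_q^{-1}[w]_1+S_q^{-1}[\partial_tw+v_q\cdot\nabla w]_0\le N_q\delta_q^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}]
Since $\rho_0=1$, we can start with $v_0,b_0,E_0,p_0,\varphi_0$ all equal to zero.
By \eqref{e:parameters} we have $\delta_q^{1/2}=N_q^6\lambda_q^{-1/3}$ and
$\lambda_{q+1}\ge2\lambda_q\ge2$. Thus $v_q$ converges uniformly to some $v$, while
$b_q$, $E_q$ and $\rho_q$ tend to zero uniformly. It follows that $v$ is a weak solution
of \eqref{e:Euler} which satisfies \eqref{e:energy}.

The sequences $[v_q]_0$ and $S_q/\lambda_q$ are bounded, so \eqref{e:increment} also
gives $[\partial_tw]_0\le C_eN_q\delta_q^{1/2}\lambda_q$. With $d=|z-z'|$ we obtain
\[
|v(z)-v(z')|\le C_e\sum_{q\ge0}(q+1)^{14c}\lambda_q^{-1/3}\min\{1,\lambda_qd\}.
\]
Split the sum at the first index for which $\lambda_qd\ge1$. This index is at most
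$1+\log_2d^{-1}$, and \eqref{e:modulus} follows with $\Gamma=14c$.

Finally, by \cite[Theorem 1.1]{CDR}, the zero-mean pressure of a weak solution in
$L^\infty_tC^\vartheta_x$, $\vartheta<1/2$, belongs to $C^{2\vartheta-\varepsilon}$ in
space and time for every small $\varepsilon>0$. This gives the assertion about $p$.
\end{proof}

\subsection{Plan of the paper}
Section \ref{s:prelim} contains the building blocks and a calculus for functions of two
scales. In Section \ref{s:step} we define the new velocity and amplitude in terms of
some unknown corrections. Sections \ref{s:perturbation}, \ref{s:energy} and
\ref{s:reynolds} estimate the perturbation, the energy and the stress, and determine
the corrections. Proposition \ref{p:iterate} is proved in Section \ref{s:conclusion}.
The appendices contain the standard estimates on Gevrey norms, transport equations and
singular integrals which we need.

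\section{Preliminaries}\label{s:prelim}

\subsection{Conventions on constants}\label{ss:constants}
From now on $q$ is fixed. We drop it, and write a subscript $+$ in place of $q+1$. For
$q_0$ large in terms of $c$, \eqref{e:parameters} implies
\begin{equation}\label{e:relations}
\begin{gathered}
\delta_+=N^{-6}\delta\le1,\qquad K=\delta_+S,\qquad S=\lambda\delta^{1/2}\ge N^{12},
\qquad\lambda=N^9\delta_+^{-3/2},\qquad\log\lambda\le P,\\
N_+\le2N,\qquad\mu_+\ge N\lambda,\qquad\bar S_+\ge NS,\qquad K_+\ge(1+P^{-1/2})K .
\end{gathered}
\end{equation}
For the bound on $\log\lambda$, note that it is at most a fixed multiple of
$c(q+1)\log P$.

There are two kinds of estimates. We write $X\lesssim Y$ if $X\le C_0Y$, where $C_0$
denotes a constant depending at most on $e$. The symbol $O$, in contrast,
\emph{hides a power of $P$}. Thus $F=O(\alpha)$ means $|F|\le P^C\alpha$. For a function
of $(x,t)$, and possibly of a further variable $\theta\in\T$, we write
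$F=O_\kappa(\alpha)$ if
\[
|D_x^i\partial_\theta^jF|\le P^{C(1+i+j)}\,\alpha\,\kappa^i\,(i+j)!^2
\qquad\text{for all }i,j\ge0 .
\]
The exponents $C$ are \emph{independent of $q$, $c$, $q_0$ and $e$}. When a hypothesis
of a lemma contains an $O$, the exponent in the conclusion depends on the one in the
hypothesis. We apply only a fixed number of lemmas in succession. So we may choose $c$
much larger than all exponents that occur, and then choose $q_0$. In particular a
quantity which is $O(N^{-1/2})$ is smaller than $P^{-100}$.

The classes $O_\kappa$ behave as expected under products, derivatives and compositions.
This is Proposition \ref{p:gevrey}, which we use without mention. All mollifiers and
fixed cutoffs are of Gevrey class $2$, and mollifiers are nonnegative.

\subsection{The shear profile and the pattern}
We write $\av{\cdot}$ for the mean over $\theta\in\T$, and $\partial_\theta^{-1}$ for the
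zero-mean primitive of a function of zero mean.

\begin{lemma}[Shear profile]\label{l:profile}
There are functions $G$ and $\varpi\ge0$ on $\T$, both $O_1(1)$, with
\begin{gather*}
\av G=0,\qquad\av{G'^2}=1,\qquad|G|\lesssim1,\qquad|G''|\lesssim P,\qquad
|GG''|\le1+C_0/P,\\
\av\varpi=1,\qquad\varpi\lesssim P^2,\qquad\varpi\,G''=0 .
\end{gather*}
\end{lemma}

\begin{proof}
Let $G_0$ be the periodic $C^{1,1}$ function which oscillates between $-1$ and $1$
according to
\[
G_0''=-\frac{1_{\{|G_0|>1/P\}}}{G_0},\qquad
G_0'^2=2\log\frac1{\max\{|G_0|,1/P\}} .
\]
Its period $L=4\int_0^1(-2\log\max\{y,1/P\})^{-1/2}dy$ lies between two positive absolute
constants, and its mean vanishes by symmetry. In each period the set
$\{|G_0|\le1/P\}$ consists of two intervals of length $2P^{-1}(2\log P)^{-1/2}$. The mean
of $G_0'^2$ equals that of $-G_0G_0''$, and is therefore at least $1-C_0/P$.

Let $G_1$ be the mollification of $G_0$ at scale $P^{-3}$. Since $|G_0'|,|G_0''|\le P$,
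both $G_0$ and $G_0'$ vary by at most $2P^{-2}$ on each interval of mollification. Hence
$|G_1G_1''|\le1+2/P$, and the mean of $G_1'^2$ is at least $1-C_0/P$. Let $G(\theta)$ be
the multiple of $G_1(L\theta)$ with $\av{G'^2}=1$. The ratio of $\sup|GG''|$ to the mean
of $G'^2$ is unchanged by this rescaling. Finally $G''$ vanishes on an interval of length
$P^{-2}$, and we take for $\varpi$ a bump of mean one on that interval.
\end{proof}

Eight families of waves will be used: a principal one ($j=0$), six auxiliary ones, and
one which adjusts the energy ($j=7$). The next lemma keeps them apart. Let
$\one=(1,1,1)$.

\begin{lemma}[Pattern]\label{l:pattern}
There are $N\Z^3$-periodic functions $\eta_0,\dots,\eta_7\ge0$ on $\R^3$, all $O_1(1)$
and with disjoint supports, such that:
\begin{itemize}
\item[(a)] $\eta_0^2\le1+C_0/P$, $\eta_j^2\lesssim P$ and $|\nabla\eta_j|\lesssim P^3$.
\item[(b)] $\eta_j(y+\one)=\eta_j(y)$ and $\int_0^1\eta_j^2(y+t\one)\,dt=1$ for all $y$.
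\item[(c)] There is an $N\Z^3$-periodic $H=O_1(1)$ with $\partial_2H=O_1(N^{-1})$ and
$\Delta H=\eta_7^2-1+O_1(N^{-1})$.
\item[(d)] There is a locally finite, $N\Z^3$-invariant family of cutoffs
$\omega:\R^3\to[0,1]$, uniformly $O_1(1)$, with disjoint supports of diameter
$\lesssim N$. The sets $\{\omega=1\}$ cover $\bigcup_j\supp\eta_j$, and each
$\supp\omega$ meets exactly one $\supp\eta_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Divide $(0,1)$ into intervals $J_0,\dots,J_8$, with $|J_i|=1/P$ for $i\ge1$. For an
interval $J\subset(0,1)$ let $u_J$ be a $1$-periodic cutoff with values in $[0,1]$ and
$|u_J'|\lesssim P$. We take it supported in the points of $J$ at distance at least
$1/(100P)$ from $\partial J$, and equal to $1$ at those at distance at least $1/(50P)$.
Put
\[
\hat\eta_i=u_{J_i}(y_1)\,u_{(0,1)}(y_2)\,u_{(0,1)}(y_3)\quad(i\le6),\qquad
\hat\eta_i=u_{J_i}(y_1)\,u_{(0,1)}(y_3)\quad(i=7,8).
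\]
Each coordinate of $y+t\one$, $0\le t\le1$, runs once around the circle. Hence
$\int_0^1\hat\eta_i^2(y+t\one)\,dt\ge|J_i|-6/(50P)$. Let $\tilde\eta_i$ be $\hat\eta_i$
divided by the square root of this integral. Fix $1$-periodic functions
$\varrho_7,\varrho_8\ge0$, each supported in one proper arc of $\T$, with
$\varrho_7^2+\varrho_8^2=1$. Set
\[
\eta_j=\tilde\eta_j\quad(j\le6),\qquad
\eta_7=\sum_{i=7,8}\varrho_i\Bigl(\frac{y_2-y_1}N\Bigr)\tilde\eta_i(y_1,y_3).
\]
Then (a) and (b) hold. For $i=7,8$ the function $\tilde\eta_i^2$ has mean one on $\T^2$,
so $\tilde\eta_i^2-1=\Delta H_i$ for a periodic $H_i(y_1,y_3)=O_1(1)$. The function
$H=\sum_i\varrho_i^2((y_2-y_1)/N)H_i$ satisfies (c). The supports of the $\eta_j$ fall
into pieces of diameter $\lesssim N$ at mutual distance at least $1/(50P)$. Mollifying
the indicator functions of small neighbourhoods of these pieces gives (d).
\end{proof}

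\subsection{Functions of two scales}
Fix cutoffs $\Theta_1,\Theta_2:\R\to[0,1]$. The first vanishes on $(-\infty,\frac34]$ and
equals $1$ on $[1,\infty)$. The second vanishes on $(-\infty,\frac18]$ and equals $1$ on
$[\frac14,\infty)$. Define
\[
\varphi_1=\Theta_1(\varphi),\qquad k=\Theta_2(\varphi)\nabla\xi,\qquad
n=\Theta_2(\varphi)\frac{\nabla\xi}{|\nabla\xi|},
\]
extended by zero outside $\Omega$. The factor $\Theta_2$ only serves to make $k$ and $n$
globally defined. Whenever $|k|$ or $|k|^{-1}$ appears below, it multiplies a function
supported in $\{\varphi\ge\frac12\}$.

A \emph{profile} is a smooth function $F(x,t,\theta)$ which does not depend on $\theta$
where $\varphi<\frac12$. We set $F^\sharp(x,t)=F(x,t,\lambda\xi(x,t))$, with the obvious
meaning outside $\Omega$. The operator $D_t$ acts on profiles at fixed $\theta$. By
\eqref{e:H_phase},
\[
D_tF^\sharp=(D_tF)^\sharp,\qquad\nabla F^\sharp=(\tilde\nabla F)^\sharp,\qquad
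\text{where }\tilde\nabla=\nabla_x+\lambda k\,\partial_\theta .
\]
If $F=O_\kappa(\alpha)$ and $\kappa\le\lambda$, then $F^\sharp=O_\lambda(\alpha)$.

We call $F$ \emph{slow of size $\alpha$} if $F=O_\mu(\alpha)$ and
$D_tF=O_\mu(\alpha\bar S)$. We have $D_t\nabla\xi=-Dv^T\nabla\xi$ and $D_tb=f-Dv\,b$.
So the inductive hypotheses show that $\varphi,k,n$ are slow of size $1$, that $b$ is
slow of size $\delta^{1/2}$, and that $f$ is slow of size $K\delta^{-1/2}$.

For matrix profiles we write $M\equiv M'$ if $\div(M-M')^\sharp$ is the gradient of a
periodic function.

\begin{lemma}\label{l:null}
Let $\mu\le\kappa\le\lambda$.
\begin{itemize}
\item[(a)] If $F=O_\kappa(\alpha)$, then
$\int F^\sharp\,dx=\int\av F\,dx+O(\alpha\kappa/\lambda)$.
\item[(b)] If $M=O_\kappa(\alpha)$ is a matrix profile, $\av M=0$ and $Mk$ is parallel to
$k$, then $M\equiv O_\kappa(\alpha\kappa/\lambda)$.
\end{itemize}
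\end{lemma}

\begin{proof}
For (a) put $X=k\,\partial_\theta^{-1}(F-\av F)/(\lambda|k|^2)$. Then
$(F-\av F)^\sharp=\div X^\sharp-(\div_xX)^\sharp$.

For (b), after subtracting a multiple of $\Id$ we may assume $Mk=0$. Let
$F=\partial_\theta^{-1}M$ and $W_{ijl}=(F_{ij}k_l-F_{il}k_j)/(\lambda|k|^2)$. Since $W$ is
antisymmetric in $j,l$, the matrix $\partial_lW^\sharp_{ijl}$ is divergence free. It
equals $(M_{ij}+\partial_{x_l}W_{ijl})^\sharp$.
\end{proof}

\subsection{The operators $\cT^\pm$}
We never invert the divergence. Instead we replace a matrix by a symmetric or an
antisymmetric one which exerts almost the same force, up to a gradient.

\begin{definition}
For a matrix profile $M$, with $\tilde M=M-\av M$, let
\[
(\cT^\pm M)_{ij}=\Delta^{-1}\bigl(\partial_j\partial_l\av M_{il}\pm\partial_i\partial_l\av M_{jl}\bigr)
+(\tilde Mn)_i\,n_j\pm n_i\,(\tilde Mn)_j .
\]
\end{definition}

\begin{lemma}\label{l:T}
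The profile $\cT^+M$ is symmetric and $\cT^-M$ is antisymmetric. If
$M=O_\kappa(\alpha)$ with $\mu\le\kappa\le\lambda$, then
\[
\cT^\pm M=O_\kappa(\alpha),\qquad\cT^\pm M\equiv M+O_\kappa(\alpha\kappa/\lambda),\qquad
[D_t,\cT^\pm]M=O_\kappa(\alpha\bar S).
\]
\end{lemma}

\begin{proof}
The first and third estimates follow from Proposition \ref{p:CZ} and the slowness of $n$.
The divergence of the nonlocal term differs from $\div\av M$ by a gradient. Lemma
\ref{l:null}(b) applies to the difference between the local terms and $\tilde M$.
\end{proof}

\section{The inductive step}\label{s:step}

\subsection{The new velocity}
For an antisymmetric matrix profile $A$ let
\[
U=\div_xA+\lambda\,\partial_\theta A\,k,\qquad v_+=v+U^\sharp=v+\div A^\sharp .
\]
Then $v_+$ is divergence free and has zero mean. Using $\div v=0$ one computes
\[
D_tU^\sharp+U^\sharp\cdot\nabla v=\div(\cL A)^\sharp,\qquad
\cL A:=D_tA+Dv\,A-A\,Dv^T .
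\]
If the new amplitude is $b_+=B^\sharp$, then \eqref{e:ER} gives
\begin{gather}
\partial_tv_++\div(v_+\otimes v_++b_+\otimes b_+)+\nabla p=\div\cR^\sharp,\label{e:new_eq}\\
\cR:=\cL A+U\otimes U-b\otimes b-E+B\otimes B .\label{e:R_def}
\end{gather}
Let $e_*$ be the mollification of $e$ at scale $N^{-8}S^{-1}$. By \eqref{e:relations},
\begin{equation}\label{e:estar}
|e_*-e|\lesssim\delta_+N^{-20},\qquad|e_*'|\lesssim1,\qquad|e_*''|\lesssim\delta_+S^2 .
\end{equation}
The energy defect is
\[
\cE(t):=\int\bigl(|v_+|^2+|b_+|^2\bigr)\,dx-(1-\rho_+)e_*(t).
\]
We have to make $\cR$ and $\cE$ very small while preserving \eqref{e:H_phase} and
\eqref{e:H_flux}.

The principal part of $A$, and the corresponding velocity, are
\begin{equation}\label{e:A0}
A_0=G(\theta)\,\frac{b\otimes k-k\otimes b}{\lambda|k|^2},\qquad
U_0=G'b+O_\mu(\delta^{1/2}N^{-8}).
\end{equation}
We also define
\[
\sigma=\lambda|k|\,b,\qquad r=-\frac{f-(f\cdot n)n}{\lambda|k|}.
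\]
These vectors are orthogonal to $n$, supported in $\{\varphi=1\}$, and slow of sizes $S$
and $\delta_+$ respectively. By \eqref{e:H_flux} and \eqref{e:H_size},
\begin{equation}\label{e:sigma_r}
|\sigma||r|\le K,\qquad|\sigma|\le P^8S,\qquad|r|\le2P^8\delta_+ .
\end{equation}

\subsection{The model amplitudes}
Put
\[
s=\bigl(|\sigma|^2+P^{-16}S^2\bigr)^{1/2},\qquad\beta=P^{-1}(K/s)^{1/2},\qquad
B_0=G\,\frac r\beta+\varphi_1\beta\,n .
\]
From \eqref{e:sigma_r} we get $|r|s\le3K$ and $P^{-8}S\le s\le2P^8S$. Consequently
\begin{equation}\label{e:beta}
|r|\le3P^2\beta^2,\qquad\beta^2|\sigma|\le P^{-2}K,\qquad
\beta|\sigma|\lesssim P^3K\delta_+^{-1/2},\qquad|B_0|\lesssim P^5\delta_+^{1/2}.
\end{equation}
The mean stress of this wave is
\[
Q:=\av{B_0\otimes B_0}=\av{G^2}\beta^{-2}r\otimes r+\varphi_1^2\beta^2n\otimes n,\qquad
|Q|\lesssim P^{10}\delta_+ .
\]

Let $d_1,\dots,d_6$ be the vectors $(\be_i\pm\be_l)/\sqrt2$ with $i<l$, and let
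$d_7=\be_2$. Every symmetric matrix has a unique expansion
$M=\sum_{j=1}^6\gamma_j(M)\,d_j\otimes d_j$. The $\gamma_j$ are linear and
$\gamma_j(\Id)=\frac12$. Define
\[
\epsilon=P^{-20}\delta_+,\qquad\bar\rho(t)=\tfrac13\bigl(\rho\,e_*(t)-7\epsilon\bigr),\qquad
\varpi_1=1+\varphi_1\,(\varpi(\theta)-1)\ge0,
\]
and
\[
B_j=\bigl(\epsilon+\varpi_1\gamma_j(\bar\rho\,\Id-Q)\bigr)^{1/2}d_j\quad(1\le j\le6),
\qquad B_7=\epsilon^{1/2}d_7 .
\]
Since $\bar\rho$ is comparable to $P^{11}\delta_+$, we have
$\gamma_j(\bar\rho\,\Id-Q)\ge0$. All the $B_j$ are therefore slow of size
$\delta_+^{1/2}$. For $j\ge1$,
\begin{equation}\label{e:aux}
\epsilon\le|B_j|^2\lesssim P^{13}\delta_+,\qquad
|B_j|^2=\epsilon\quad\text{wherever }G''\sigma\ne0 .
\end{equation}
Indeed, $G''\sigma\neq0$ forces $\varphi_1=1$ and $\varpi=0$.

\begin{lemma}\label{l:model}
We have $\sum_{j=0}^7\av{|B_j|^2}=\rho\,e_*$ and
\[
\sum_{j=0}^7B_j\otimes B_j\equiv G\,(r\otimes n+n\otimes r)+O_\mu(\delta_+N^{-8}).
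\]
\end{lemma}

\begin{proof}
The sum equals
\[
G(r\otimes n+n\otimes r)+\bar\rho\,\Id+\epsilon\sum_{j=1}^7d_j\otimes d_j
+(G^2-\av{G^2})\frac{r\otimes r}{\beta^2}+(\varpi_1-1)(\bar\rho\,\Id-Q).
\]
The second and third terms do not depend on $x$. The last two have zero mean and map $k$
to a multiple of $k$, so Lemma \ref{l:null}(b) applies to them. The mean of the trace is
$3\bar\rho+7\epsilon$.
\end{proof}

\subsection{Moving cells}
Let $\tau=P^{30}/S$, and let $\nu$ be an integer multiple of $N$ with
$\lambda N^{-3}\le\nu\le2\lambda N^{-3}$. Note that $\nu\ge N^6$. We call a profile
\emph{regular of size $\alpha$} if $D_t^iF=O_\nu(\alpha S^i)$ for $i=0,1,2$.

Introduce the tilted time
\[
T(x,t)=t/\tau+N^2\sin(2\pi x_1).
\]
Since $v$ has zero mean, $v=O_\mu(\bar S)$. Proposition \ref{p:Dtv} gives
$D_tv=O_\mu(\bar S^2)$. Hence
\begin{equation}\label{e:clock}
D_tT=\tau^{-1}\bigl(1+O_\mu(N^{-3})\bigr),\qquad D_t^2T=O_\mu(S^2),\qquad
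\nabla T=O_\mu(N^2).
\end{equation}
The $l$-th \emph{layer}, $l\in\Z$, is the set $\{lN^2<T<(l+1)N^2\}$. On it
$|t-t_l|\le2N^2\tau$, where $t_l=lN^2\tau$. For such times let $\Phi_l$ solve
$D_t\Phi_l=0$ with $\Phi_l(x,t_l)=x$. Proposition \ref{p:transport} gives
\begin{equation}\label{e:Phi}
D\Phi_l=\Id+O_\mu(N^{-3}).
\end{equation}
Let $\zeta:\R\to[0,1]$ vanish within distance $1/P$ of $N^2\Z$ and equal $1$ at distance
at least $2/P$, with $\zeta=O_1(1)$ and $|\zeta'|\lesssim P$. On the $l$-th layer set
\[
y_l=\nu\Phi_l-\frac{Pt}\tau\one,\qquad\chi_j=\zeta(T)\,\eta_j(y_l).
\]
The $\chi_j$ are smooth functions on $\T^3\times\R$ with disjoint supports. They are
regular of size $1$, and
\begin{equation}\label{e:chi}
\chi_0^2\le1+C_0/P,\qquad\chi_j^2\lesssim P,\qquad|D_t\chi_j|\lesssim P^4/\tau .
\end{equation}

Let $\zeta_l=O_1(1)$ be a cutoff supported in $(lN^2,(l+1)N^2)$ and equal to $1$ on the
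part of $\supp\zeta$ in that interval. Consider the functions $\zeta_l(T)\omega(y_l)$,
with $\omega$ as in Lemma \ref{l:pattern}(d), modulo integer translations in $x$. They
form a locally finite family $\{\omega_I\}$ of cutoffs on $\T^3\times\R$, regular of size
$1$ and with disjoint supports. We call these supports \emph{cells}. Each cell has a
layer $l$ and a \emph{type} $j$, and $\supp\chi_j$ is covered by the sets
$\{\omega_I=1\}$ of type $j$. On a cell, $\Phi_l$ lifts to an $\R^3$-valued map whose
range has diameter $O(N^2/\nu)$. All estimates below are uniform in $I$.

Choose a point $z_I$ in each cell, and write $F_I(\theta)=F(z_I,\theta)$. If $F$ is slow
of size $\alpha$, then
\begin{equation}\label{e:freeze}
F=F_I+O_\nu(\alpha N^{-3})\qquad\text{on the cell }I .
\end{equation}
Indeed, following trajectories to time $t_l$ costs a factor $\bar SN^2\tau=O(N^{-3})$,
and comparing their endpoints costs $O(\mu N^2/\nu)=O(N^{-3})$. Each $x$-derivative gains
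the factor $\mu/\nu\le N^{-5}$. For a cell of type $j$ we abbreviate $(B_j)_I$ to $B_I$.

\subsection{Averaging along trajectories}
Let $\phi$ be a mollification of $1_{[-1/2,1/2]}*1_{[-1/2,1/2]}$ supported in $(-2,2)$,
and put $\phi_m(t)=\phi(t/\tau-m)$, so that $\sum_m\phi_m=1$. Let $F$ be a scalar profile.
On each trajectory of $v$, and for each $\theta$, let $\pi_m$ be the affine function of
$t$ determined by
\begin{equation}\label{e:moments}
\int\phi_m\,(\chi_j^2\pi_m-F)\,(t/\tau-m)^i\,dt=0,\qquad i=0,1 .
\end{equation}
With integrals again taken along trajectories, define
\[
\cA_jF=\sum_m\phi_m\pi_m,\qquad
\cB_jF=\sum_m\int_{-\infty}^t(t-t')\bigl[\phi_m(\chi_j^2\pi_m-F)\bigr](t')\,dt' .
\]
In the special case $F=1$ we write
\[
a_j=\cA_j1,\qquad h_j=\chi_j^2a_j,\qquad\psi_j=\cB_j1 .
\]

\begin{lemma}\label{l:average}
These operators are well defined, and $D_t^2\cB_jF=\chi_j^2\cA_jF-F$. If
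$F=O_\nu(\alpha)$, then $\cA_jF$ is regular of size $\alpha$ and $\cB_jF$ is regular of
size $\alpha S^{-2}$. Moreover
\begin{equation}\label{e:a}
|a_j-1|\lesssim1/P,\qquad|D_ta_j|\lesssim1/\tau .
\end{equation}
\end{lemma}

\begin{proof}
Follow a trajectory during a time interval of length at most $4\tau$. By
\eqref{e:clock}, we have $\zeta(T)=1$ except on at most one subinterval, of length
$\lesssim\tau/P$. Within a layer, $\eta_j^2(y_l)$ is nonnegative and $\tau/P$-periodic in
$t$, with mean one. Hence $|\int(\chi_j^2-1)\,dt|\lesssim\tau/P$ over any such interval.
Integrating by parts, we see that the matrix
\[
\tau^{-1}\int\phi_m\chi_j^2\,(t/\tau-m)^{i+i'}dt,\qquad i,i'\in\{0,1\},
\]
of the system \eqref{e:moments} is within $C_0/P$ of the fixed positive definite matrix
$\int\phi(t)t^{i+i'}dt$. So the system is uniquely solvable, and \eqref{e:a} holds.

The two coefficients of $\pi_m$ in the basis $1$, $t/\tau-m$ are constant along
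trajectories. They are $O_\nu(\alpha)$ by Proposition \ref{p:transport}. By
\eqref{e:moments}, the $m$-th summand of $\cB_jF$ vanishes for $|t/\tau-m|\ge2$. The
remaining assertions follow by differentiating, and by Proposition \ref{p:transport}
once more.
\end{proof}

\subsection{The new phase and the new amplitude}
The corrections will be chosen in the following class.

\begin{definition}\label{d:admissible}
A pair $(A,g)$, $g=(g_1,\dots,g_7)$, is \emph{admissible} if:
\begin{itemize}
\item $A$ is an antisymmetric profile with $A-A_0=O_\nu(\delta_+/S)$ and
$D_t(A-A_0)=O_\nu(\delta_+)$;
\item $g_1,\dots,g_6$ are scalar profiles, regular of size $\delta_+/N$;
\item $g_7=O(\delta_+/N)$ is a smooth function of $t$ alone.
\end{itemize}
\end{definition}

Given such a pair, let $D_t^+=\partial_t+v_+\cdot\nabla$. Then
\[
D_t^+F^\sharp=(D_tF+\cX F)^\sharp,\qquad
\cX:=U\cdot\tilde\nabla=U\cdot\nabla_x+\lambda(U\cdot k)\,\partial_\theta .
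\]

Consider a cell $I$ of type $j$ in the $l$-th layer. If $j\ge1$, choose a unit vector
$m_I$ orthogonal to $\sigma_I$ and $d_j$, and set $\vartheta_I=0$. If $j=0$, choose a
unit vector $m_I$ orthogonal to $\sigma_I$ and $k_I$, and set
$\vartheta_I=r_I\cdot m_I/(\beta_I^2|k_I|)$, with $\vartheta_I=0$ when $r_I=0$. These
choices require three dimensions. In both cases the vector
$\ell_I^0(\theta)=m_I-\vartheta_IG(\theta)k_I$ satisfies
\begin{equation}\label{e:ell0}
\ell_I^0\cdot\sigma_I=0,\qquad\ell_I^0\cdot B_I=0,\qquad
1\le|\ell_I^0|\lesssim\begin{cases}P^2,&j=0,\\1,&j\ge1,\end{cases}
\end{equation}
where we used \eqref{e:beta}. Set
\[
\Xi_I^0=m_I\cdot\Phi_l-\lambda^{-1}\vartheta_I\,\partial_\theta^{-1}G .
\]
For $|t-t_l|\le2N^2\tau$ let $\Psi_I$ be the solution, on $\T^3\times\T$, of
\begin{equation}\label{e:Psi}
(D_t+\cX)\Psi_I=-\Theta_2(\omega_I)\,\cX\Xi_I^0,\qquad\Psi_I|_{t=t_l}=0 .
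\end{equation}
On the cell we define
\[
\xi_+=(\Xi_I^0+\Psi_I)^\sharp,\qquad\ell_I=\tilde\nabla(\Xi_I^0+\Psi_I),\qquad
\Pi_I=\Id-\frac{\ell_I\otimes\ell_I}{|\ell_I|^2}.
\]
Lemma \ref{l:basic} will show that $|\ell_I|\ge\frac12$. Finally, $B=0$ outside the cells,
and on the cell $I$
\begin{equation}\label{e:B}
B=\chi_j\Pi_I\tilde B_I,\qquad
\tilde B_I=\begin{cases}a_0^{1/2}B_I,&j=0,\\[2pt]
\bigl(a_j|B_I|^2+g_j\bigr)^{1/2}d_j,&j\ge1 .\end{cases}
\end{equation}
The last radicand is at least $\epsilon/2$, by \eqref{e:aux} and \eqref{e:a}. Let
$\varphi_+=\Theta_1(\sum_I\omega_I)$. Then $\varphi_+=1$ on $\supp b_+$, and
\eqref{e:H_phase} holds at stage $q+1$ by construction.

\begin{remark}
All the functions of $(x,t,\theta)$ which we construct are profiles. Those built from
$b$, $f$ and $\varphi_1$ do not depend on $\theta$ where $\varphi<\frac34$. Only two
operations enlarge the set on which a function depends on $\theta$. One is freezing on a
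cell. The other is integration along the characteristics of $D_t$ or $D_t+\cX$ for a
time $O(N^2/S)$. Since $U=O(\delta^{1/2})$, each of them changes the value of $\varphi$ by
$O(N^{-3})$, and they are applied a bounded number of times in succession.
\end{remark}

\section{Estimates on the perturbation}\label{s:perturbation}

\begin{lemma}\label{l:basic}
Let $(A,g)$ be admissible. Then
\begin{equation}\label{e:U}
U=G'b+O_\nu(\delta^{1/2}N^{-6}),\qquad D_tU=O_\nu(\delta^{1/2}S),\qquad Dv_+=O_\lambda(S).
\end{equation}
If $F$ is regular of size $\alpha$, then
\begin{equation}\label{e:Dtplus}
D_t^+F^\sharp=(D_tF)^\sharp+O_\lambda(\alpha SN^{-3}),\qquad
(D_t^+)^2F^\sharp=O_\lambda(\alpha S^2).
\end{equation}
On each cell,
\begin{equation}\label{e:cell}
Dv_+=(G''\sigma_I\otimes n_I)^\sharp+O(SN^{-3}),\qquad\ell_I=\ell_I^0+O_\nu(N^{-1}).
\end{equation}
Finally,
\begin{equation}\label{e:BB}
B\otimes B=\sum_{j=0}^7h_j\,B_j\otimes B_j+O_\nu(\delta_+N^{-1}).
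\end{equation}
\end{lemma}

\begin{proof}
Since $\lambda\delta_+/S=\delta^{1/2}N^{-6}$, the estimates \eqref{e:U} follow from
\eqref{e:A0}, Definition \ref{d:admissible} and the identity
$[D_t,\nabla_x]=-Dv^T\nabla_x$. Differentiating $U^\sharp$, and using
$\lambda b\otimes k=\sigma\otimes n$ and \eqref{e:freeze}, we get the first part of
\eqref{e:cell}.

As $b\cdot k=0$, both $\nu U$ and $\lambda U\cdot k$ are $O_\nu(SN^{-3})$. So $\cX$ maps
$O_\nu(\alpha)$ to $O_\nu(\alpha SN^{-3})$. Also, by \eqref{e:U}, $[D_t,\cX]$ maps
$O_\nu(\alpha)$ to $O_\nu(\alpha S^2)$. This proves \eqref{e:Dtplus}. It also shows that
Proposition \ref{p:transport} applies to $D_t+\cX$, in the variables $(\nu x,\theta)$,
for times $O(N^2/S)$.

On the cell, \eqref{e:Phi} and \eqref{e:freeze} give
\[
\tilde\nabla\Xi_I^0=D\Phi_l^Tm_I-\vartheta_IGk=\ell_I^0+O_\nu(N^{-3}),\qquad
U=G'b_I+O_\nu(\delta^{1/2}N^{-3}).
\]
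By \eqref{e:ell0} we have $b_I\cdot\ell_I^0=0$. So the right side of \eqref{e:Psi} is
$O_\nu(\delta^{1/2}N^{-3})$, and
\begin{equation}\label{e:Psi_est}
\Psi_I=O_\nu(N^2S^{-1}\delta^{1/2}N^{-3})=O_\nu(\lambda^{-1}N^{-1}),\qquad
\tilde\nabla\Psi_I=O_\nu(N^{-1}).
\end{equation}
This completes the proof of \eqref{e:cell}. Together with $\ell_I^0\cdot B_I=0$ it yields
\begin{equation}\label{e:B_approx}
B=\chi_ja_j^{1/2}B_I+O_\nu(\delta_+^{1/2}N^{-1})\qquad\text{on a cell of type }j .
\end{equation}
Now \eqref{e:BB} follows from \eqref{e:freeze} and the disjointness of the cells.
\end{proof}

Next we describe the effect of changing the pair. For a matrix profile $M$ let
\[
\cJ M=-\lambda\,\bigl\langle G''\,(b\otimes Mk+Mk\otimes b)\bigr\rangle .
\]
This is the mean interaction of a corrector with the shear. The operator $\cJ$ multiplies
sizes by $S$, and $[D_t,\cJ]$ multiplies them by $S\bar S$. The profile $\cJ M$ does not
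depend on $\theta$, and $\cJ M=0$ if $M$ does not depend on $\theta$.

\begin{lemma}\label{l:linear}
Let $(A,g)$ and $(A+\hat A,g+\hat g)$ be admissible, with $\hat A=O_\nu(\alpha/S)$,
$\hat g=O_\nu(\alpha)$ and $\alpha\le\delta_+$. Denote by $\mathrm d$ the change of a
quantity when the first pair is replaced by the second. Then
\begin{align}
\mathrm d(\cL A+U\otimes U)&\equiv(D_t+\cJ)\hat A+O_\nu(\alpha N^{-3}),\label{e:lin1}\\
\mathrm d\int|v_+|^2\,dx&=\int\tr\cJ\hat A\,dx+O(\alpha N^{-3}),\label{e:lin2}\\
\mathrm d(B\otimes B)&=\sum_{j=1}^7\chi_j^2\,\hat g_j\,d_j\otimes d_j+O_\nu(\alpha N^{-1}).
\label{e:lin3}
\end{align}
In particular $\mathrm d\cE=O(\alpha)$.
\end{lemma}

\begin{proof}
We have $\cL\hat A=D_t\hat A+O_\nu(\alpha N^{-5})$. The change of $U$ is
\[
\hat U=\lambda\,\partial_\theta\hat A\,k+O_\nu(\alpha\delta^{-1/2}N^{-3})
=O_\nu(\alpha\delta^{-1/2}).
\]
By \eqref{e:U},
\[
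\mathrm d(U\otimes U)=\lambda G'\bigl(b\otimes\partial_\theta\hat Ak+\partial_\theta\hat Ak\otimes b\bigr)
+O_\nu(\alpha N^{-3}).
\]
The leading term is $O_\nu(\alpha)$ and has mean $\cJ\hat A$. It annihilates $k$, because
$b\cdot k=0$ and $\hat A$ is antisymmetric. So Lemma \ref{l:null}(b) gives
\eqref{e:lin1}. Lemma \ref{l:null}(a) gives \eqref{e:lin2}, since
$\int v\cdot\hat U^\sharp=-\int Dv:\hat A^\sharp=O(\alpha N^{-5})$.

The change $\hat\Psi_I$ of $\Psi_I$ vanishes at $t=t_l$ and solves
\[
\bigl(D_t+(U+\hat U)\cdot\tilde\nabla\bigr)\hat\Psi_I
=-\hat U\cdot\bigl(\Theta_2(\omega_I)\tilde\nabla\Xi_I^0+\tilde\nabla\Psi_I\bigr)
=O_\nu(\alpha\delta^{-1/2}),
\]
where we used \eqref{e:Psi_est}. Hence $\mathrm d\ell_I$ and $\mathrm d\Pi_I$ are
$O_\nu(\lambda N^2S^{-1}\alpha\delta^{-1/2})=O_\nu(N^2\alpha/\delta)$. Their contribution
to $\mathrm d(B\otimes B)$ is $O_\nu(\alpha N^{-4})$. For $j\ge1$ the change of $g_j$
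contributes $\chi_j^2\hat g_j\,\Pi_Id_j\otimes\Pi_Id_j$, and
$\Pi_Id_j=d_j+O_\nu(N^{-1})$. This proves \eqref{e:lin3}.
\end{proof}

The operator $\cJ$ is not small on the time scale $\tau$, but it is nilpotent. This is
why two moments were imposed in \eqref{e:moments}.

\begin{lemma}[Corrector]\label{l:corrector}
Let $F=O_\nu(\alpha)$, $Z=O_\nu(\alpha/S)$ and $Y=O_\nu(\alpha/S^2)$ be matrix profiles with
\[
D_tZ=F+O_\nu(\alpha N^{-3}),\qquad D_tY=Z+O_\nu(\alpha S^{-1}N^{-3}).
\]
Then the antisymmetric profile $\hat A=-\cT^-Z+\cT^-\cJ\cT^-Y$ satisfies
\[
\hat A=O_\nu(\alpha/S),\qquad D_t\hat A=O_\nu(\alpha),\qquad\cJ\hat A=-\cJ\cT^-Z,
\]
and $(D_t+\cJ)\hat A\equiv-F+O_\nu(\alpha N^{-3})$.
\end{lemma}

\begin{proof}
The second term of $\hat A$ does not depend on $\theta$, so $\cJ$ annihilates it. Lemma
\ref{l:T} gives the bound on $\hat A$, and also
\[
D_t\hat A=-\cT^-F+\cT^-\cJ\cT^-Z+O_\nu(\alpha N^{-3})
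\equiv-F+\cJ\cT^-Z+O_\nu(\alpha N^{-3}).\qedhere
\]
\end{proof}

Recall that $D_t^2\psi_j=h_j-1$ and that the $B_j$ are slow. So Lemma \ref{l:corrector}
applies with $\alpha=\delta_+$ and
\begin{equation}\label{e:first}
F=\sum_{j=0}^7(h_j-1)B_j\otimes B_j,\qquad Z=\sum_{j=0}^7(D_t\psi_j)B_j\otimes B_j,\qquad
Y=\sum_{j=0}^7\psi_jB_j\otimes B_j .
\end{equation}
Let $A_1$ be the resulting corrector. The pair $(A_0+A_1,0)$ is admissible. We call it
the \emph{first approximation}.

\section{Estimates on the energy}\label{s:energy}

The motion of the pattern and the tilt of the layers have the following consequence: the
weights $h_j$ average to one in space, at every fixed time.

\begin{lemma}\label{l:equi}
If $F=F(x,t)=O_\mu(\alpha)$, then for every $t$
\[
\int(h_j-1)F\,dx=O(\alpha N^{-1}),\qquad\int(D_t\psi_j)F\,dx=O(\alpha S^{-1}N^{-1}).
\]
\end{lemma}

\begin{proof}
The Fourier transform of $\phi$ vanishes to second order at the nonzero integer
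frequencies. Hence $\int\phi(t)t^iu(t)\,dt=0$ for $i=0,1$ whenever $u$ is $1$-periodic with
zero mean.

Let $(x,t)$ lie in the $l$-th layer, with $\dist(T,N^2\Z)>10$. By \eqref{e:clock}, its
trajectory stays in that layer, and in $\{\zeta(T)=1\}$, for times within $4\tau$ of $t$.
Lemma \ref{l:pattern}(b) then shows that $\pi_m=1$ in the definition of $\cA_j1$, for all
$m$ with $|t/\tau-m|<2$. At such a point, therefore,
\[
h_j-1=\eta_j^2(y_l)-1,\qquad
D_t\psi_j=\sum_{|t/\tau-m|<2}\int_{-\infty}^t\phi_m(t')
\Bigl(\eta_j^2\bigl(\nu\Phi_l(x,t)-\tfrac{Pt'}\tau\one\bigr)-1\Bigr)dt' .
\]
For fixed $t$, both right sides are $N\Z^3$-periodic functions of $\nu\Phi_l$ with zero
mean.

At most four layers meet the time slice $t$. For each of them, tile $\T^3$ by the
preimages under $\Phi_l(\cdot,t)$ of cubes of side $N/\nu$, and recall that $\Phi_l$
preserves volume. On a tile, $F$ varies by $O(\alpha N^{-4})$ and $T$ varies by less than
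$1$. So the tiles on which the above formulas hold contribute $O(\alpha N^{-4})$ and
$O(\alpha S^{-1}N^{-4})$ to the two integrals. The rest of $\T^3$ is contained in
$\{\dist(T,N^2\Z)\le11\}$. There $\sin(2\pi x_1)$ lies in at most four intervals of length
$22N^{-2}$, so this set has measure $\lesssim N^{-1}$.
\end{proof}

\begin{lemma}\label{l:energy}
For the first approximation, $\cE=O(\delta_+N^{-1})$.
\end{lemma}

\begin{proof}
Since $\av{A_0}=0$, Lemma \ref{l:null}(a) gives
\begin{align*}
\int v\cdot U_0^\sharp&=-\int Dv:A_0^\sharp=O(\bar S\delta^{1/2}\lambda^{-1}N^{-8})
=O(\delta_+N^{-7}),\\
\int|U_0^\sharp|^2&=\int|b|^2+O(\delta N^{-8})=\int|b|^2+O(\delta_+N^{-2}).
\end{align*}
By \eqref{e:H_error} and \eqref{e:estar}, it follows that
$\int|v+U_0^\sharp|^2=(1-\rho)e_*+O(\delta_+/N)$.

The operator $\cJ\cT^-$ involves only the local part of $\cT^-$, so it commutes with
multiplication by functions of $(x,t)$. Thus
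\[
\cJ A_1=-\sum_j(D_t\psi_j)\,\cJ\cT^-(B_j\otimes B_j),\qquad
\cJ\cT^-(B_j\otimes B_j)=O_\mu(\delta_+S).
\]
By \eqref{e:lin2} and Lemma \ref{l:equi}, adding $A_1$ changes $\int|v_+|^2$ by
$O(\delta_+/N)$. Finally, \eqref{e:BB} and Lemmas \ref{l:null}(a), \ref{l:equi} and
\ref{l:model} give
\[
\int|b_+|^2=\sum_j\int h_j\av{|B_j|^2}+O(\delta_+/N)=\rho\,e_*+O(\delta_+/N).
\]
Since $\rho_+=O(\delta_+N^{-6})$, the lemma follows.
\end{proof}

The remaining defect will be removed by means of $g_7$. For an admissible pair we can
write
\begin{equation}\label{e:R1R2}
b_+\otimes b_+=R_1+g_7(t)R_2,\qquad\mathfrak m(t):=\int\tr R_2\,dx .
\end{equation}
Here $R_2=\chi_7^2(\Pi_Id_7\otimes\Pi_Id_7)^\sharp$ on the cells of type $7$, and $R_2=0$
elsewhere. None of $v_+$, $R_1$, $R_2$ depends on $g_7$.

\begin{lemma}\label{l:storage}
We have $\frac12\le\mathfrak m\le2$ and $\chi_7^2\,d_7\otimes d_7\equiv O_\nu(N^{-1})$.
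\end{lemma}

\begin{proof}
We have $\tr R_2=h_7/a_7+O(N^{-1})$, so the first claim follows from \eqref{e:a} and Lemma
\ref{l:equi}. For the second, let $u=\nu^{-2}\zeta^2(T)H(y_l)$ on the $l$-th layer, with
$H$ as in Lemma \ref{l:pattern}(c). By \eqref{e:clock} and \eqref{e:Phi},
\[
\Delta u=\chi_7^2-\zeta^2(T)+O_\nu(N^{-1}),\qquad\nabla\partial_2u=O_\nu(N^{-1}).
\]
The divergence of
$\Delta u\,\be_2\otimes\be_2-\nabla\partial_2u\otimes\be_2-\be_2\otimes\nabla\partial_2u$ is
$-\nabla\partial_2^2u$. The matrix $\zeta^2(T)\be_2\otimes\be_2$ is divergence free, because
$T$ does not depend on $x_2$.
\end{proof}

\section{Estimates on the Reynolds stress}\label{s:reynolds}

\begin{lemma}\label{l:stress}
For the first approximation, $\cR\equiv O_\nu(\delta_+N^{-1})$.
\end{lemma}

\begin{proof}
We have $A_0k=Gb/\lambda$, and $D_tk=-Dv^Tk$ on $\supp b$. Hence
\[
(\cL A_0)k=D_t(A_0k)+Dv\,A_0k=\lambda^{-1}Gf .
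\]
By the definition of $r$, the profile $\cL A_0+G(r\otimes n+n\otimes r)$ maps $k$ to a
multiple of $k$. It has zero mean and is
$O_\mu(\bar S\delta^{1/2}/\lambda)=O_\mu(\delta_+N)$. Next,
\[
U_0\otimes U_0-b\otimes b=(G'^2-1)\,b\otimes b+O_\mu(\delta N^{-8}),
\]
and the leading term has zero mean and annihilates $k$. Since
$\delta N^{-8}=\delta_+N^{-2}$, Lemma \ref{l:null}(b) and \eqref{e:H_error} give
\[
\cL A_0+U_0\otimes U_0-b\otimes b-E\equiv-G(r\otimes n+n\otimes r)+O_\mu(\delta_+N^{-1}).
\]
We now add $A_1$. By \eqref{e:lin1}, Lemma \ref{l:corrector}, \eqref{e:first} and
\eqref{e:BB},
\[
\cR\equiv-G(r\otimes n+n\otimes r)-\sum_j(h_j-1)B_j\otimes B_j+\sum_jh_jB_j\otimes B_j
+O_\nu(\delta_+N^{-1}).
\]
Lemma \ref{l:model} concludes the proof.
\end{proof}

\begin{lemma}\label{l:newton}
Let $\alpha\le\delta_+/N$. Suppose that some admissible pair has
$\cR\equiv O_\nu(\alpha)$ and $\cE=O(\alpha)$. Then there is an admissible pair with
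$\cR\equiv O_\nu(\alpha/N)$ and $\cE=0$.
\end{lemma}

\begin{proof}
Let $\cR\equiv M=O_\nu(\alpha)$, and put $F_j=\gamma_j(\cT^+M)$ for $1\le j\le6$. Define
\[
\hat g_j=-\cA_jF_j,\qquad Y=-\sum_{j=1}^6(\cB_jF_j)\,d_j\otimes d_j .
\]
By Lemma \ref{l:average}, the $\hat g_j$ are regular of size $\alpha$, the profile $Y$ is
regular of size $\alpha/S^2$, and
\[
\sum_{j=1}^6\chi_j^2\hat g_j\,d_j\otimes d_j=-\cT^+M+D_t^2Y .
\]
Let $\hat A$ be given by Lemma \ref{l:corrector} with $Z=D_tY$ and $F=D_t^2Y$, and let
$\hat g_7=0$. The pair $(A+\hat A,g+\hat g)$ is admissible. By Lemmas \ref{l:linear} and
\ref{l:T}, it has $\cE=O(\alpha)$ and
\[
\cR\equiv M-D_t^2Y+(-\cT^+M+D_t^2Y)+O_\nu(\alpha/N)\equiv O_\nu(\alpha/N).
\]
Now subtract from $g_7$ the function $\cE/\mathfrak m=O(\alpha)$, computed for this new
pair. By \eqref{e:R1R2}, the energy defect becomes zero. By \eqref{e:lin3} and Lemma
\ref{l:storage}, we still have $\cR\equiv O_\nu(\alpha/N)$.
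\end{proof}

So far we have no bounds on the derivatives of $g_7$. They come from the energy balance.

\begin{proposition}\label{p:final}
There is an admissible pair with
\begin{equation}\label{e:final}
\cR\equiv O_\nu(\delta_+N^{-8}),\quad\cE=O(\delta_+N^{-8}),\quad
g_7'=O(\delta_+SN^{-1/2}),\quad g_7''=O(\delta_+S^2).
\end{equation}
For this pair,
\begin{equation}\label{e:second}
D_t^+Dv_+=O_\lambda(S^2),\qquad
(D_t^+)^i\nabla\xi_+=O_\lambda(S^i)\ \text{ on }\{\varphi_+>0\},\quad i=0,1,2 .
\end{equation}
\end{proposition}

\begin{proof}
By Lemmas \ref{l:energy} and \ref{l:stress}, we can start from the first approximation and
apply Lemma \ref{l:newton} seven times. We obtain a pair with
$\cR\equiv M=O_\nu(\delta_+N^{-8})$ and $\cE=0$. By \eqref{e:new_eq}, for a suitable
pressure $\tilde p$,
\begin{equation}\label{e:intermediate}
\partial_tv_++\div\bigl(v_+\otimes v_++R_1+g_7R_2-M^\sharp\bigr)+\nabla\tilde p=0 .
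\end{equation}
Proposition \ref{p:Dtv} gives the first estimate in \eqref{e:second}. The second one then
follows from $D_t^+\nabla\xi_+=-Dv_+^T\nabla\xi_+$. Combining these with \eqref{e:B} and
\eqref{e:Dtplus}, we find that for $i=0,1,2$
\[
(D_t^+)^iR_1=O(\delta_+S^i),\qquad(D_t^+)^iR_2=O(S^i),\qquad\mathfrak m^{(i)}=O(S^i).
\]
Differentiate the identity $\cE=0$, and use \eqref{e:intermediate} for the derivative of
$\int|v_+|^2$. This gives $g_7'=u_1+u_2$, where
\begin{align*}
\mathfrak m\,u_1&=(1-\rho_+)e_*'-g_7\mathfrak m'-\int\tr D_t^+R_1\,dx
-2\int(R_1+g_7R_2):Dv_+\,dx,\\
\mathfrak m\,u_2&=2\int M^\sharp:Dv_+\,dx .
\end{align*}
Thus $u_2=O(\delta_+SN^{-8})$ and $g_7'=O(\delta_+S)$. Using the latter bound,
\eqref{e:estar} and \eqref{e:second}, we get $u_1'=O(\delta_+S^2)$.

Let $g_7^*$ be the mollification of $g_7$ at scale $N^{-8}S^{-1}$. Then
\[
g_7^*-g_7=O(\delta_+N^{-8}),\qquad g_7^*=O(\delta_+N^{-1}),\qquad(g_7^*)''=O(\delta_+S^2).
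\]
Interpolation between the last two bounds gives $(g_7^*)'=O(\delta_+SN^{-1/2})$. Replace
$g_7$ by $g_7^*$. This leaves $v_+$ and $\xi_+$ unchanged. It changes $\cR$ by
$O_\nu(\delta_+N^{-8})$ and $\cE$ by $O(\delta_+N^{-8})$.
\end{proof}

\section{Conclusion of the proof}\label{s:conclusion}

We take the pair of Proposition \ref{p:final}, with
$\cR\equiv M=O_\nu(\delta_+N^{-8})$, and set $E_+=-M^\sharp$. Then \eqref{e:ER} holds at
stage $q+1$ for a suitable $p_+$, and so does \eqref{e:H_phase}. Let
$f_+=D_t^+b_++Dv_+\,b_+$.

\subsection{The pointwise bounds}
Here we keep track of the powers of $P$.

\begin{lemma}\label{l:sharp}
On $\{\varphi_+>0\}$ we have $|\nabla\xi_+|\lesssim P^2$ and
\[
|b_+||\nabla\xi_+|\lesssim P^7\delta_+^{1/2},\qquad|f_+|\lesssim P^4K\delta_+^{-1/2},\qquad
|b_+||f_+|\le(1+C_0/P)K .
\]
\end{lemma}

\begin{proof}
We work at a point of $\{\varphi_+>0\}$ in a cell $I$ of type $j$. All profiles are
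evaluated at $\theta=\lambda\xi$. By \eqref{e:beta}, \eqref{e:aux}, \eqref{e:chi} and
\eqref{e:a},
\[
h_0^{1/2}|B_I|\lesssim P^5\delta_+^{1/2}\quad(j=0),\qquad
h_j^{1/2}|B_I|\lesssim P^7\delta_+^{1/2}\quad(j\ge1).
\]
Together with \eqref{e:ell0}, \eqref{e:cell} and \eqref{e:B_approx}, this proves the bounds
on $|\nabla\xi_+|$ and $|b_+||\nabla\xi_+|$.

\smallskip
\noindent\textbf{The material derivative of $b_+$.} Since $\sigma_I\cdot\ell_I^0=0$,
\eqref{e:cell} gives
\[
D_t^+\nabla\xi_+=-Dv_+^T\nabla\xi_+=O(SN^{-1}),\qquad\text{hence}\qquad
D_t^+\Pi_I^\sharp=O(SN^{-1}).
\]
By \eqref{e:final}, $\tilde B_I$ is regular of size $\delta_+^{1/2}$, and
$D_t(\tilde B_I-a_j^{1/2}B_I)=O(\delta_+^{1/2}SN^{-1/2})$. Also $D_tB_I=0$. So
\eqref{e:Dtplus} yields
\[
|D_t^+b_+|\le|D_t(\chi_ja_j^{1/2})|\,|B_I|+O(\delta_+^{1/2}SN^{-1/2})
\lesssim\frac{P^4}\tau\,P^7\delta_+^{1/2}=P^{-19}K\delta_+^{-1/2}.
\]
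Using \eqref{e:cell} and \eqref{e:B_approx} for the term $Dv_+b_+$, we conclude that
\begin{align}
|f_+|&\le h_j^{1/2}\,|B_I\cdot n_I|\,|G''|\,|\sigma_I|+C_0P^{-19}K\delta_+^{-1/2},\label{e:f1}\\
|b_+||f_+|&\le h_j\,|B_I|\,|B_I\cdot n_I|\,|G''|\,|\sigma_I|+C_0P^{-12}K .\label{e:f2}
\end{align}

\smallskip
\noindent\textbf{Cells of type $j\ge1$.} By \eqref{e:aux}, the leading terms in
\eqref{e:f1} and \eqref{e:f2} vanish unless $|B_I|^2=P^{-20}\delta_+$. Moreover
$h_j\lesssim P$ and $|G''||\sigma_I|\lesssim P^9S$. Thus $|f_+|\lesssim K\delta_+^{-1/2}$ and
$|b_+||f_+|\lesssim P^{-10}K$.

\smallskip
\noindent\textbf{Cells of type $0$.} Here $h_0\le1+C_0/P$, $|B_I\cdot n_I|\le\beta_I$ and
$|B_I|\le|G||r_I|/\beta_I+\beta_I$. The bound on $f_+$ follows from \eqref{e:f1} and
\eqref{e:beta}. Finally, by Lemma \ref{l:profile}, \eqref{e:sigma_r} and \eqref{e:beta},
\[
|B_I|\,|B_I\cdot n_I|\,|G''|\,|\sigma_I|\le|GG''|\,|r_I||\sigma_I|+|G''|\,\beta_I^2|\sigma_I|
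\le(1+C_0/P)K .
\]
We insert this in \eqref{e:f2}.
\end{proof}

\subsection{Proof of Proposition \ref{p:iterate}}
We check the remaining hypotheses at stage $q+1$.

\smallskip
\noindent\textbf{The bound \eqref{e:H_flux}.} It follows from Lemma \ref{l:sharp}, because
$K_+\ge(1+P^{-1/2})K$.

\smallskip
\noindent\textbf{The bounds \eqref{e:H_size} and \eqref{e:H_slow}.} The profiles
$\chi_j\tilde B_I$ and $\varphi_+$ are regular of sizes $\delta_+^{1/2}$ and $1$. By
\eqref{e:U}, \eqref{e:Dtplus} and \eqref{e:second}, and since
$\delta_+^{1/2}S=K\delta_+^{-1/2}$,
\begin{gather*}
b_+=O_\lambda(\delta_+^{1/2}),\qquad f_+=O_\lambda(K\delta_+^{-1/2}),\qquad
\nabla\xi_+,\ \varphi_+=O_\lambda(1),\\
Dv_+,\ D_t^+\varphi_+=O_\lambda(S),\qquad D_t^+f_+=O_\lambda(SK\delta_+^{-1/2}).
\end{gather*}
As $\mu_+\ge N\lambda$, every $F=O_\lambda(\alpha)$ satisfies
\begin{equation}\label{e:absorb}
\|F\|_{\mu_+}\le\max\{[F]_0,\ \alpha N^{-1/2}\}.
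\end{equation}
So \eqref{e:H_size} follows from Lemma \ref{l:sharp} and $|\nabla\xi_+|\ge\frac12$, and
\eqref{e:H_slow} follows from $\bar S_+\ge NS$.

\smallskip
\noindent\textbf{The bounds \eqref{e:H_error}.} By \eqref{e:final}, \eqref{e:estar} and
\eqref{e:absorb}, both left sides are $O(\delta_+N^{-8})$. The required bound is
$\delta_{q+2}/N_+=\delta_+N_+^{-7}$, and $N_+\le2N$.

\smallskip
\noindent\textbf{The bound \eqref{e:increment}.} By \eqref{e:U}, $w=U^\sharp$ satisfies
$w=O_\lambda(\delta^{1/2})$ and $D_tw=O(\delta^{1/2}S)$.

\smallskip
The inductive hypotheses contain only explicit exponents, and Lemma \ref{l:newton} was
applied seven times. Hence the exponents hidden in the symbols $O$ are bounded by an
absolute constant. We fix $c$, and then $q_0$, as described in Section
\ref{ss:constants}. This completes the proof.\qed

\appendix

\section{Gevrey norms}

In the variables $(\kappa x,\theta)$ the class $O_\kappa$ becomes $O_1$, so it suffices to
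discuss the latter. Time is a parameter. We use the classical norms (see for instance
\cite{MS})
\[
|F|_\varrho=\sum_{m\ge0}\frac{\varrho^m[F]_m}{m!^2}.
\]
The statement $F=O_1(\alpha)$ is equivalent to $|F|_\varrho\le P^C\alpha$ for some
$\varrho=P^{-C}$.

\begin{proposition}\label{p:gevrey}
If $F=O_1(\alpha)$ and $F'=O_1(\alpha')$, then $FF'=O_1(\alpha\alpha')$ and
$DF=O_1(\alpha)$. If $DX=O_1(1)$, and $F=O_1(\alpha)$ on the range of $X$, then
$F\circ X=O_1(\alpha)$. In particular, if $F=O_1(\alpha)$ and $F\ge P^{-C}\alpha$, then
$F^{\pm1/2}=O_1(\alpha^{\pm1/2})$.
\end{proposition}

\begin{proof}
The Leibniz rule gives $|FF'|_\varrho\le|F|_\varrho|F'|_\varrho$, and the definition gives
$|DF|_{\varrho/2}\lesssim\varrho^{-1}|F|_\varrho$. By the formula of Fa\`a di Bruno,
\[
\frac{[F\circ X]_m}{m!}\le\sum_{i=1}^m\frac{[F]_i}{i!}
\sum_{\substack{m_1+\dots+m_i=m\\m_1,\dots,m_i\ge1}}\ \prod_{l=1}^i\frac{[X]_{m_l}}{m_l!}.
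\]
In each term $i!\,m_1!\cdots m_i!\le m!$. Hence $|F\circ X|_\varrho\le|F|_{\varrho'}$
whenever $\sum_{m\ge1}\varrho^m[X]_m/m!^2\le\varrho'$. The last sum is at most
$\varrho|DX|_\varrho$, so this condition holds after decreasing $\varrho$ by a power of
$P$.
\end{proof}

\section{Estimates for transport equations}

\begin{proposition}\label{p:transport}
Let $X$ and $H$ be smooth and periodic in space, with $DX=O_1(\Sigma)$. Let $F$ solve
\[
\partial_tF+X\cdot\nabla F=H,\qquad F|_{t=t_0}=0,
\]
for $|t-t_0|\le t_*$, where $\Sigma t_*=O(N^{-1})$. If $H=O_1(\alpha)$, then
$F=O_1(\alpha t_*)$. If $DH=O_1(\alpha)$, then $DF=O_1(\alpha t_*)$.
\end{proposition}

\begin{proof}
Assume $t\ge t_0$, and take the seminorms of $F$ at fixed time. Differentiating the
equation and following characteristics, we get for almost every $t$
\[
\frac d{dt}[F]_m\le[H]_m+\sum_{i=1}^m\binom m{i-1}[DX]_{m-i}[F]_i .
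\]
Choose $\varrho_0=P^{-C}$ such that the assumed bounds hold in the norm
$|\cdot|_{\varrho_0}$. Put $\varrho(t)=\varrho_0\exp(-(t-t_0)|DX|_{\varrho_0})$, which is at
least $\varrho_0/2$. Since $\binom m{i-1}\le i\binom mi^2$, the terms containing $DX$ are
absorbed by those containing $\varrho'$, and for every $m_0$
\[
\frac d{dt}\sum_{m=1}^{m_0}\frac{\varrho(t)^m[F]_m}{m!^2}
\le\sum_{m\ge1}\frac{\varrho_0^m[H]_m}{m!^2}.
\]
Integrate and let $m_0\to\infty$. For the first assertion use in addition
$[F]_0\le t_*[H]_0$.
\end{proof}

\section{Singular integrals and a commutator estimate}

The usual logarithmic loss in the supremum norm is harmless here, since
$\log\lambda\le P$.

\begin{proposition}\label{p:CZ}
Let $\cC=\partial_i\partial_j\Delta^{-1}$ on $\T^3$, and let $1\le\kappa\le\lambda$. Suppose
that $F=O_\kappa(\alpha)$, $Du=O_\kappa(\Sigma)$ and $\div u=0$. Then
$\cC F=O_\kappa(\alpha)$ and $[u\cdot\nabla,\cC]F=O_\kappa(\alpha\Sigma)$.
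\end{proposition}

\begin{proof}
Regard functions on $\T^3$ as periodic functions on $\R^3$. A Littlewood--Paley
decomposition gives $\cC=\sum_{m\ge0}\cC_m$. Here $\cC_m$ is convolution with
$\mathsf K_m=2^{3m}\mathsf K(2^m\cdot)$, and $\mathsf K$ is a Schwartz function of integral
zero. Hence $[\cC_mF]_0\lesssim\min\{[F]_0,2^{-m}[F]_1\}$. Moreover
\[
[u\cdot\nabla,\cC_m]F(x)=\int\mathsf K_m(y)\bigl(u(x)-u(x-y)\bigr)\cdot\nabla F(x-y)\,dy .
\]
This is $\lesssim2^{-m}[u]_1[F]_1$. After an integration by parts it is also
$\lesssim[u]_1[F]_0$. Splitting the sum at $2^m=\lambda$, we obtain
\[
[\cC F]_0\lesssim P[F]_0+\lambda^{-1}[F]_1,\qquad
\bigl[[u\cdot\nabla,\cC]F\bigr]_0\lesssim[u]_1\bigl(P[F]_0+\lambda^{-1}[F]_1\bigr).
\]
The operator $\cC$ commutes with derivatives, and the commutator obeys the Leibniz rule as
a bilinear function of $(u,F)$. The higher order bounds follow.
\end{proof}

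\begin{proposition}\label{p:Dtv}
Let $\partial_tu+\div(u\otimes u+R)+\nabla\pi=0$ and $\div u=0$ on $\T^3\times\R$. Suppose
that $Du=O_\kappa(\Sigma)$ and $R=O_\kappa(\Sigma^2/\kappa^2)$, where
$1\le\kappa\le\lambda$. Then $(\partial_t+u\cdot\nabla)u$ and
$(\partial_t+u\cdot\nabla)Du$ are $O_\kappa(\Sigma^2)$.
\end{proposition}

\begin{proof}
We have $-\Delta\pi=\tr(Du\,Du)+\div\div R$, so $D^2\pi=O_\kappa(\Sigma^2)$ by Proposition
\ref{p:CZ}. The field $W=(\partial_t+u\cdot\nabla)u=-\nabla\pi-\div R$ therefore satisfies
$DW=O_\kappa(\Sigma^2)$. It has zero mean, so $W=O_\kappa(\Sigma^2)$ as well. Finally,
$(\partial_t+u\cdot\nabla)Du=DW-Du\,Du$.
\end{proof}

\end{document}
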